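\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Spanners and Sharper Transport Estimates\\ from Coarse Nearest Neighbor Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Andoni, Paez, Singal and Zhang reduced spanner construction and Wasserstein approximation in arbitrary metrics to batch $c$-approximate nearest neighbor search ($c$-BANN). The factor $c$ multiplies each of their guarantees. We study when it really has to be paid, and prove the following for every metric on $n$ points.
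\begin{enumerate}[label=(\arabic*)]
\item With $\tO(n^{1/j})$ calls to $c$-BANN one can build a spanner with $O(kn^{1+1/k})$ edges and distortion $\max\{2k-1,O(cj)\}$. For fixed $j$ and $k$, both terms are optimal up to a constant factor. For a fixed integer $c$, truly subquadratic $c$-BANN yields the classical $(2k-1)$-spanner in truly subquadratic time, as a black box, exactly when $k>c$.
\item Truly subquadratic $c$-BANN for \emph{any} constant $c$ gives a truly subquadratic $(3+\eps)$-approximation of the Earth Mover's Distance $\sfW_1$, and a $(1+\eps)$-approximation of $\sfW_q$ for every $q<1$.
\item For every $q>1$, approximating $\sfW_q$ within a factor less than $c$ takes $\Omega(n^2)$ queries.
\end{enumerate}
In particular, for every fixed $p>2$ the Earth Mover's Distance over high-dimensional $\ell_p$ has a truly subquadratic $(3+\eps)$-approximation, where the earlier reduction gives $O(\log p)$. The main ingredient uses no nearest neighbor search. In any metric, it estimates $\sfW_1$ in truly subquadratic time, with additive error proportional to the cost of a clustering instead of the diameter.
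\end{abstract}

\section{Introduction}

A $t$-spanner of a metric $\calM=([n],\sfd)$ is a graph $H$ on $[n]$, with edges weighted by $\sfd$, whose shortest path distance satisfies
\[
\sfd_H(x,y)\le t\cdot\sfd(x,y)\qquad\text{for all }x,y\in[n].
\]
Every metric has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges \cite{ADDJS93}, and the Erd\H{o}s girth conjecture predicts that this cannot be improved. The standard constructions read all $n^2$ distances. So does the standard way of computing the Wasserstein distance $\sfW_q$, which is one of the main uses of geometric spanners.

Andoni, Paez, Singal and Zhang \cite{APSZ26} showed that both tasks can be done in subquadratic time whenever batch $c$-approximate nearest neighbor search ($c$-BANN) can. With $\tO(n^{1/k})$ calls they build a spanner of distortion $O(ck)$ with $\tO(n^{1+1/2k})$ edges, and they deduce an $O(ck^{2-1/q})$-approximation of $\sfW_q$. They also prove that distortion $\Omega(ck)$ is necessary with so few calls.

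Outside Euclidean-like spaces, the known values of $c$ are large. The resulting spanner is then far from the classical one, since at a given size its distortion is worse by a factor of order $c$. The introduction of \cite{APSZ26} points out that it is unclear whether the classical spanner can be built in subquadratic time.

\begin{question}\label{q:spanner}
Does coarse nearest neighbor search suffice to reach the classical size-distortion trade-off in subquadratic time?
\end{question}

A spanner answers nearest neighbor queries, so a transport algorithm that passes through a spanner cannot beat the best available $c$. It is not clear that transport itself has this limitation.

\begin{question}\label{q:transport}
Can Wasserstein distances be approximated in subquadratic time more accurately than nearest neighbors?
\end{question}

We answer Question \ref{q:spanner} affirmatively: $c$ sets a threshold on the distortion, and above that threshold it costs nothing. The answer to Question \ref{q:transport} changes at $q=1$. For $q\le1$ the approximation factor can be made independent of $c$, while for $q>1$ no black-box algorithm beats $c$.

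\subsection{Our Results}

Distances between distinct points lie in $[1,\Delta]$, and probability masses are multiples of $1/U$. The notation $\tO$ hides factors polylogarithmic in $n$, $\Delta$ and $U$. We use the oracle of \cite{APSZ26}.

\begin{definition}[$c$-BANN Oracle]
Given $Q,X\subseteq[n]$, a $c$-BANN oracle returns for each $x\in Q$ a point $y\in X$ with $\sfd(x,y)\le c\cdot\sfd(x,X)$, together with $\sfd(x,y)$. Its runtime on sets of size at most $s$ is $\tau(s)$. The oracle is \emph{$\delta$-subquadratic}, for $\delta\in(0,1]$, if $\tau(s)=O(s^{2-\delta})$.
\end{definition}

\subsubsection{Spanner Construction and its Tightness}

Our first result separates the size of the spanner from the number of oracle calls.

\begin{theorem}\label{thm:tradeoff}
Let $\calM$ have a $c$-BANN oracle, and let $j,k\le\log n$ be positive integers. In time $\tO(\tau(n)\,n^{1/j})$ one can construct, with high probability, a spanner with $O(kn^{1+1/k})$ edges and distortion $\max\{2k-1,\,24cj\}$.
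\end{theorem}

Take $k$ of order $cj$. For the same time and, up to a constant, the same distortion as in \cite{APSZ26}, the size drops from $n^{1+1/2j}$ to $n^{1+O(1/cj)}$. If any truly subquadratic runtime is acceptable, the threshold falls to $2c+1$.

\begin{theorem}\label{thm:threshold}
Let $\calM$ have a $\delta$-subquadratic $c$-BANN oracle, and let $k\ge c+1$ be an integer. In time $\tO(n^{2-\delta/k})$ one can construct, with high probability, a $(2k-1)$-spanner with $O(kn^{1+1/k})$ edges.
\end{theorem}

Our lower bounds use the query model of \cite{APSZ26}, which counts the pairs reported by a $c$-BANN oracle or by an exact distance oracle.

\begin{theorem}\label{thm:lower}
Fix $c>1$. Any randomized algorithm that solves either of the following problems with probability $2/3$ must learn $\Omega(n^2)$ pairs.
\begin{enumerate}[label=(\alph*)]
\item Construct a spanner with $o(n^2)$ edges and distortion less than $2c$.
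\item Approximate $\sfW_q$ within a factor $t$, for fixed $q\in(1,\infty]$ and $t<c$.
\end{enumerate}
\end{theorem}

For integer $c$, part (a) shows that the condition $k\ge c+1$ in Theorem \ref{thm:threshold} is exactly right. In Theorem \ref{thm:tradeoff}, for fixed $j$ and $k$, graphs of high girth force distortion $\Omega(k)$, and the lower bound of \cite{APSZ26} forces distortion $\Omega(cj)$. The best distortion is therefore $\Theta(k+cj)$.

\subsubsection{Applications}

\begin{definition}[Wasserstein-$q$ Distance]
For distributions $\mu,\nu$ on $[n]$ and $q\in(0,\infty)$, let $\sfW_q(\mu,\nu)^q$ be the minimum of $\sum_{x,y}\pi(x,y)\,\sfd(x,y)^q$ over couplings $\pi$ of $\mu$ and $\nu$. Let $\sfW_\infty$ be the limit as $q\to\infty$. The Earth Mover's Distance (EMD) is $\sfW_1$.
\end{definition}

Our main result shows that part (b) of Theorem \ref{thm:lower} has no analogue for $q\le 1$.

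\begin{theorem}\label{thm:transport}
For all $c\ge1$ and $\delta,\eps,q\in(0,1]$ there is $\gamma>0$ with the following property. If $\calM$ has a $\delta$-subquadratic $c$-BANN oracle, then in time $\tO(n^{2-\gamma})$ one can compute a number $Z$ such that, with high probability,
\[
\sfW_q(\mu,\nu)\ \le\ Z\ \le\
\begin{cases}
(3+\eps)\,\sfW_q(\mu,\nu)&\text{if }q=1,\\
(1+\eps)\,\sfW_q(\mu,\nu)&\text{if }q<1.
\end{cases}
\]
\end{theorem}

Thus $c$ affects only the exponent of the runtime. Some oracle is needed, because with distance queries alone every constant-factor approximation of EMD takes $\Omega(n^2)$ queries \cite{BCIS05}. The core of the proof, however, applies to every metric.

\begin{theorem}\label{thm:hubs}
For every $\eps>0$ there is $\gamma>0$ with the following property. Suppose we have distance queries to an arbitrary metric, and a nonempty set $S\subseteq[n]$ with $|S|\le n^\gamma$. In time $\tO(n^{2-\gamma})$ one can compute a number $Z$ such that, with high probability,
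\[
|Z-\sfW_1(\mu,\nu)|\ \le\ \eps\,\sfW_1(\mu,\nu)+\eps\sum_x|\mu(x)-\nu(x)|\cdot\sfd(x,S).
\]
\end{theorem}

For $\ell_p^d$ with $p>2$ there is an oracle with $c=O(\log p/\rho)$ and $\tau(s)=\tO(s^{1+\rho})d^{O(1)}$ \cite[Theorem 1.7]{AN25}. For $\ell_\infty^d$ the same holds with $c=O(\log\log d/\rho)$ \cite{Ind01}. The factor $d^{O(1)}$ simply multiplies our runtimes.

\begin{corollary}[$\ell_p$ Instantiation]
Fix $\eps>0$.
\begin{enumerate}[label=(\roman*)]
\item For every fixed $p>2$, EMD over $\ell_p^d$ can be $(3+\eps)$-approximated in time $\tO(n^{2-\Omega(1)})d^{O(1)}$. For fixed $q<1$, $\sfW_q$ can be $(1+\eps)$-approximated within a bound of the same form.
\item There is a constant $C$ such that, for $C\eps^{-2}\log\log d\le k\le\log n$, a $(2k-1)$-spanner of $n$ points in $\ell_\infty^d$ with $O(kn^{1+1/k})$ edges can be built in time $\tO(n^{1+\eps})d^{O(1)}$.
\end{enumerate}
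\end{corollary}

The transport results have three limitations. They estimate the distance and do not list a coupling. The saving $\gamma$ is very small; by \cite{ABRR25}, it must tend to zero with $\eps$ in Theorem \ref{thm:hubs}. Finally, we do not know whether the factor $3$ at $q=1$ can be lowered.

\subsection{Related Work}

\paragraph{Geometric spanners.}
Fast spanners in high dimension were first built from locality-sensitive hashing \cite{HIS13}. For $\ell_\infty^d$, Krauthgamer, Petruschka and Petruschka \cite{KPP26} construct sparse covers and spanners quickly, with a multiplicative $\log\log d$ loss. The closest work to ours is \cite{APSZ26}. Lemma \ref{lem:lists} is a scale-free version of its hashing argument, and we follow it in using the clustering of Baswana and Sen \cite{BS07}. Treating sparse and dense neighborhoods separately through random hubs is a standard idea, as in \cite{TZ05}.

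\paragraph{Wasserstein approximation in general metric spaces.}
Beretta and Rubinstein \cite{BR24} estimate EMD in truly subquadratic time with additive error $\eps$ times the diameter, building on the matching algorithm of Bhattacharya, Kiss and Saranurak \cite{BKS23}. That error corresponds to $|S|=1$ in Theorem \ref{thm:hubs}, and their algorithm is our main subroutine. The multiplicative approximations obtained from nearest neighbor search in \cite{AS14,APSZ26} depend on the quality of the search.

\paragraph{Wasserstein approximation in high-dimensional $\ell_p$ spaces.}
For $p\in[1,2]$, EMD has truly subquadratic $(1+\eps)$-approximations, through directed Steiner spanners \cite{AZ23} or through a reduction to closest pair \cite{BCJW25}. Both approaches rely on proximity search that is itself accurate to $1+\eps$.

\subsection{Technical Overview}

\subsubsection{Upper Bounds}

\paragraph{Spanners.}
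An approximate oracle can be forced to be exact. If $y$ is the only target within distance $c\cdot\sfd(x,y)$ of $x$, the oracle must return it. Random target sets therefore reveal the pair $(x,y)$ unless the balls of radius $c\cdot\sfd(x,y)$ around both points are crowded. We pass the revealed pairs to an ordinary graph spanner algorithm, where $c$ plays no role. The endpoints of the other pairs are close to a small random set of hubs. There are so few hubs that a construction with $n^{1/2j}$ edges per hub has only $O(n)$ edges in total. Each pair is served by one of the two parts, so the distortions combine by a maximum.

\paragraph{A first attempt for transport.}
Choose $n^\gamma$ random hubs, and let $r(x)$ be the distance from $x$ to the nearest one. Pairs at distance below $r(x)/c$ can be listed. Pairs at distance above $r(x)/\eps$ can be routed through hubs. The pairs in between cannot be found, but their lengths span only a constant range, which suggests using the additive algorithm of \cite{BR24}. A direct application fails for two reasons. The additive error is too large if most of the mass travels much less than $r(x)$. It is also too large if a small amount of mass travels much more.

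\paragraph{The crux: prices at the hubs.}
We handle the long distances by duality. Put a price on each hub, and allow every point to trade with a nearby hub at that price. Matching $x$ directly to $y$ then saves at most $2\min\{r(x),r(y)\}$, however large the prices are. For fixed prices we are left with a matching problem that has locally bounded weights, and \cite{BR24} applies to it. Sampling its implicit solution gives an approximate supergradient. There are only $n^\gamma$ prices, so the ellipsoid method can optimize them.

We handle the short distances by cancelling mass along the listed pairs, with a penalty proportional to $r(x)$ on whatever remains. The penalty makes the remaining mass small enough for Theorem \ref{thm:hubs}. Committing to this cancellation loses a factor of at most $3$. For $q<1$ it loses only $1+\eps$, because dual potentials at well-separated scales can be added with almost no interference.

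\subsubsection{Lower Bounds}

Both lower bounds hide one pair at distance $1$ in a metric of diameter $c$. When $q>1$, mass moves almost for free along a finely subdivided path. We use such paths to make the value of $\sfW_q$ depend on the hidden pair alone.

\subsection{Organization of the Paper}

Section \ref{sec:prelim} collects the tools. Section \ref{sec:spanners} constructs the spanners, and Section \ref{sec:lower} proves the lower bounds. Section \ref{sec:transport} proves Theorems \ref{thm:transport} and \ref{thm:hubs}.

\section{Preliminaries}\label{sec:prelim}

Arithmetic on real numbers and distance evaluations take unit time. We assume $\log(\Delta U)\le n$, since otherwise brute force meets our time bounds. ``With high probability'' means with failure probability $n^{-C}$, for a constant $C$ as large as we wish. A randomized oracle can be brought to this level by repeating each call and keeping the closest answers. We therefore treat the oracle as always correct.

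\subsection{Spanners}

\begin{theorem}[\cite{BS07}]\label{thm:BS}
Given a weighted graph $G$ with $n$ vertices and $m$ edges, one can find in time $\tO(km)$, with high probability, a subgraph with $O(kn^{1+1/k})$ edges that preserves the distances of $G$ within a factor $2k-1$.
\end{theorem}

\subsection{Approximate Nearest Neighbor Search}

We use the oracle only through the next two lemmas. Each answer $y$ to a query point $x$ is \emph{recorded} as an edge from $x$ to $y$, where possibly $y=x$.

\begin{lemma}\label{lem:lists}
Let a family of disjoint nonempty groups $g\subseteq[n]$ and an integer $m\ge2$ be given. After $O(m(m+\log n))$ oracle calls, the following holds with high probability for every point $x$ and group $g$. The recorded edges from $x$ of length at most $c\cdot\sfd(x,g)$ reach either $g$ or at least $m$ different groups.
\end{lemma}

\begin{proof}
In each round, sample every group with probability $1/m$, and query all of $[n]$ against the union of the sampled groups. Fix $x$ and $g$. Let $\mathcal F$ be the set of groups reached so far by edges from $x$ of length at most $c\cdot\sfd(x,g)$.

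Suppose that $g\notin\mathcal F$ and $|\mathcal F|<m$. With probability at least $\frac1m(1-\frac1m)^{m-1}\ge\frac1{em}$, the next round samples $g$ and no member of $\mathcal F$. The answer for $x$ then has length at most $c\cdot\sfd(x,g)$, so it enlarges $\mathcal F$. At most $m$ such rounds are needed. The probability bound holds for every history, so a Chernoff bound and a union bound finish the proof.
\end{proof}

\begin{lemma}\label{lem:near}
Suppose the oracle is $\delta$-subquadratic. Let $S$ consist of $m\le n$ independent uniform points, and let $r(x)=\sfd(x,S)$. In time $\tO(n^2/m^\delta)$ one can list $\tO(n^2/m)$ pairs that include, with high probability, every pair with $\sfd(x,y)<\max\{r(x),r(y)\}/c$.
\end{lemma}

\begin{proof}
Let $K=\lceil C(n/m)\ln n\rceil$. With high probability, $S$ contains one of the $K$ nearest points to each $x$. Then the ball $B_x=\{z:\sfd(x,z)<r(x)\}$ has fewer than $K$ points.

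Assign the points independently and uniformly to $2K$ blocks, and split the blocks further into parts of size at most $m$. This gives $\tO(n/m)$ parts. Query every point against every part, in batches of $m$ query points. This takes $\tO((n/m)^2)$ calls of cost $\tau(m)$, and records $\tO(n^2/m)$ pairs.

Suppose $\sfd(x,y)<r(x)/c$. With probability at least $1/2$, the part containing $y$ contains no other point of $B_x$. The answer for $x$ on this part is within distance $c\cdot\sfd(x,y)<r(x)$, so it must be $y$. We repeat the procedure $O(\log n)$ times.
\end{proof}

\subsection{Wasserstein-$q$ Distance}

Let $b\in\mathbb R^n$ have zero sum, and let $\sfD$ be a metric or pseudometric. A \emph{partial plan} for $b$ is a nonnegative function $\pi$ on the pairs $(x,y)$ with $b_x>0>b_y$ whose total mass at each point $x$ is at most $|b_x|$. We write $\ell_\pi(x)$ for the unused mass at $x$. The plan is \emph{full} if $\ell_\pi=0$.

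Let $\|b\|_\sfD$ be the least cost $\sum\pi(x,y)\sfD(x,y)$ of a full plan. By Kantorovich--Rubinstein duality,
\begin{equation}\label{eq:KR}
\|b\|_\sfD=\max\{\ip{\varphi}{b}:\ \varphi\text{ is $1$-Lipschitz for }\sfD\}.
\end{equation}
In particular, $\|\cdot\|_\sfD$ satisfies the triangle inequality. For $q\le1$ the function $\sfd^q$ is a metric, and $\sfW_q(\mu,\nu)^q=\|\mu-\nu\|_{\sfd^q}$.

We use two known algorithms.

\begin{theorem}[\cite{CKLPPS22}]\label{thm:MCF}
A minimum-cost flow on $m$ edges, with integer demands and capacities at most $U$ and integer costs at most $W$, can be computed with high probability in time $m^{1+o(1)}\log U\log W$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3]{BR24}}]\label{thm:BR}
For every $\xi>0$ there is $\gamma_0>0$ with the following property. Suppose we have query access to positive costs on a complete bipartite graph with $N$ vertices on each side. In time $O(N^{2-\gamma_0})$ one can build a data structure that represents a matching $M$ and reports the mate of any vertex, if it has one, in time $O(N^{2-\gamma_0})$. With high probability, $|M|\ge(1-\xi)N$ and $M$ costs no more than the cheapest perfect matching.
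\end{theorem}

\section{Proof of Theorems \ref{thm:tradeoff} and \ref{thm:threshold}}\label{sec:spanners}

We begin with the simpler construction.

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Apply Lemma \ref{lem:near} with $m=\lceil n^{1/k}\rceil$, and apply Theorem \ref{thm:BS} to the graph of listed pairs. Add all edges between $S$ and $[n]$. The result has $O(kn^{1+1/k})$ edges. Since $k\ge2$, the runtime is $\tO(n^{2-\delta/k})$; for $k>\log n$ we run Theorem \ref{thm:BS} with $\lceil\log n\rceil$ in place of $k$.

A listed pair has distortion at most $2k-1$. Any other pair has $r(x)\le c\cdot\sfd(x,y)$. The two-edge path through the hub nearest to $x$ then has length at most
\[
2r(x)+\sfd(x,y)\le(2c+1)\,\sfd(x,y)\le(2k-1)\,\sfd(x,y).\qedhere
\]
\end{proof}

For Theorem \ref{thm:tradeoff}, let $C$ be a large constant and set
\[
B=n^{1/2j},\qquad \ell=\lceil CB\ln n\rceil,\qquad m=\lceil\ell\ln n\cdot(2+\log\Delta)\rceil.
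\]
If $m>n$, we can afford to apply Theorem \ref{thm:BS} to the complete graph. Otherwise we build two graphs $G$ and $H$ as follows.

\begin{enumerate}
\item \textbf{Exact edges.} Apply Lemma \ref{lem:lists} to the singleton groups with parameter $m$, and let $G$ consist of the recorded edges. Let $\rho(x)$ be the least radius within which the edges from $x$ reach $m$ different points, or $\infty$ if there is none.
\item \textbf{Hubs.} Make each point a hub with probability $C\ln n/m$. For each $x$ with $\rho(x)<\infty$, choose a hub $s(x)$ among those $m$ points and add the edge $(x,s(x))$ to $H$.
\item \textbf{Clustering.} For each scale $r=1,2,4,\dots,2^{\lceil\log\Delta\rceil}$, partition $\{x:\rho(x)\le cr\}$ into \emph{stars} according to the value of $s(x)$. Initially every star is a cluster, centered at its hub. In each round $i=0,\dots,2j-1$, do the following.
\begin{enumerate}
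\item Apply Lemma \ref{lem:lists} to the current clusters with parameter $\ell$. A star \emph{sees} a cluster if this records an edge of length at most $cr$ from the star to the cluster.
\item Sample each cluster with probability $1/B$. In the last round, sample none.
\item Dissolve the unsampled clusters. Each of their stars that sees a sampled cluster joins one, and adds one witnessing edge to $H$. Each of their other stars \emph{retires}, and adds to $H$ one witnessing edge for every cluster it sees.
\end{enumerate}
\end{enumerate}

\begin{lemma}\label{lem:size}
With high probability, Step 2 succeeds, every retiring star sees fewer than $\ell$ clusters, and $H$ has $O(n)$ edges.
\end{lemma}

\begin{proof}
A fixed set of $m$ points contains no hub with probability at most $n^{-C}$. Clusters are sampled after the edges are recorded, so a star that sees at least $\ell$ clusters misses all sampled ones with probability at most $(1-1/B)^\ell\le n^{-C}$. This covers every round but the last. In the last round the expected number of clusters is at most $nB^{-(2j-1)}=B$, and by a Chernoff bound there are fewer than $\ell$.

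With high probability there are $O(n\ln n/m)$ hubs. At each scale, a star adds at most $2j+\ell=O(\ell)$ edges. By the choice of $m$, Step 3 adds $O(n)$ edges over all scales. Step 2 adds at most $n$.
\end{proof}

\begin{lemma}\label{lem:stretch}
With high probability, every pair $x,y$ that is not an edge of $G$ has $\sfd_H(x,y)\le24cj\cdot\sfd(x,y)$.
\end{lemma}

\begin{proof}
Choose the scale with $\sfd(x,y)\le r<2\sfd(x,y)$. Lemma \ref{lem:lists} gives $\rho(x),\rho(y)\le c\cdot\sfd(x,y)$, so both points belong to stars at this scale.

Two points of one star are within distance $2cr$ in $H$, and a star joins a cluster by an edge of length at most $cr$. By induction, at the start of round $i$ every point of a cluster is within distance $(3i+1)cr$ of its center in $H$.

All stars eventually retire. Say the star of $x$ retires in round $i$, no later than the star of $y$. Let $g$ be the cluster containing $y$ at the start of that round, so that $\sfd(x,g)\le r$. The star of $x$ sees fewer than $\ell$ clusters, so by Lemma \ref{lem:lists} it sees $g$. It therefore adds an edge to $g$, and
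\[
\sfd_H(x,y)\le2cr+cr+2(3i+1)cr\le12jcr\le24cj\cdot\sfd(x,y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tradeoff}]
Apply Theorem \ref{thm:BS} to $G$, and output the union of the result with $H$. The size and distortion follow from Lemmas \ref{lem:size} and \ref{lem:stretch}. The construction makes $\tO(m^2+\ell^2)=\tO(n^{1/j})$ oracle calls, and $G$ has $\tO(n^{1+1/j})$ edges. Since $\tau(n)\ge n$, the runtime follows.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

In each part we define a \emph{null} metric and $\Theta(n^2)$ \emph{planted} metrics. All of them have diameter at most $c$. A planted metric is obtained from the null metric by lowering some distances, never below $1$. Different planted metrics lower disjoint sets of pairs.

\paragraph{The adversary's policy.}
On every instance, the oracle returns an exact nearest neighbor for the null metric, with fixed tie-breaking, and reports its true distance. This is legal on a planted metric. If the distance to the true nearest neighbor was not lowered, the answer is still exact. Otherwise that distance is at least $1$, and every answer is within distance $c$.

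Fix the random coins of an algorithm that learns $o(n^2)$ pairs, and run it on the null metric. The run is identical on any planted metric in which none of the learned pairs was lowered. This is the case for all but an $o(1)$ fraction of the planted metrics.

\begin{proof}[Proof of (a)]
In the null metric all distances equal $c$. A planted metric lowers one pair to $1$. A uniformly random pair is, with probability $1-o(1)$, neither learned nor an edge of the output. Every path between its endpoints then has at least two edges of length $c$, so the distortion is at least $2c$. By averaging, the algorithm fails with probability $1-o(1)$ on some planted metric.
\end{proof}

\begin{proof}[Proof of (b)]
Take two points $u$ and $v$, and attach $N$ paths, called legs, to each of them. Every leg has $L$ edges of length $c/L$, where $L\ge c$ is a large constant. Thus $n=2NL+2$. The null metric is the distance in this forest, truncated at $c$. A planted metric first adds an edge of length $1$ between the tip of a leg of $u$ and the tip of a leg of $v$. This lowers only distances between those two legs, and none that involve $u$ or $v$. There are $N^2$ planted metrics.

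Let $\mu$ be uniform on $[n]\setminus\{v\}$ and $\nu$ uniform on $[n]\setminus\{u\}$. In the null metric, mass $1/(n-1)$ must cross between the two trees, so $(n-1)\sfW_q^q\ge c^q$. In a planted metric, shift the mass by one step along the path from $u$ to $v$. This gives
\[
(n-1)\sfW_q^q\le1+2L(c/L)^q,
\]
which tends to $1$ as $L$ grows, because $q>1$. For $q=\infty$ the two bounds on $\sfW_\infty$ are $c$ and $1$. For large $L$ the two values of $\sfW_q$ differ by a factor greater than $t$. A $t$-approximation would therefore distinguish the null metric from a random planted one, which we have seen is impossible.
\end{proof}

\section{Application to $\sfW_q$ Distance Approximation}\label{sec:transport}

We first deduce Theorem \ref{thm:transport} from Theorem \ref{thm:hubs}. The latter is proved in Section \ref{sec:hubs} for an arbitrary zero-sum vector in place of $\mu-\nu$.

Fix $q\le1$, and write $\sfD=\sfd^q$, $b=\mu-\nu$ and $T=\|b\|_\sfD$. Let $S$ and $r$ be as in Lemma \ref{lem:near}, with $m$ to be chosen later. For a constant $0<\lambda\le2^{-1/q}/c$, define the penalty $p(x)=(\lambda r(x))^q$, and let
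\[
P(\lambda)=\min_{\text{partial plans }\pi}\ \sum_{x,y}\pi(x,y)\sfD(x,y)+\sum_x\ell_\pi(x)p(x).
\]
For an optimal $\pi$, denote the first sum by $C$ and the second by $Q$. Let $b'_x=\operatorname{sign}(b_x)\ell_\pi(x)$ be the remaining mass, and let $T'=\|b'\|_\sfD$.

\begin{lemma}\label{lem:cancel}
Given the list of Lemma \ref{lem:near}, an optimal $\pi$ can be found in time $\tO((n^2/m)^{1+o(1)})$. It uses only pairs with $\sfd(x,y)<2^{1/q}\lambda\max\{r(x),r(y)\}$. Moreover,
\[
C+Q\le T,\qquad T\le C+T',\qquad T'\le 2T,\qquad \sum_x|b'_x|\,\sfD(x,S)\le\lambda^{-q}T.
\]
\end{lemma}

\begin{proof}
A pair with $\sfD(x,y)\ge p(x)+p(y)$ can be dropped from a plan without increasing the objective. Every other pair satisfies the stated bound, and is therefore listed. So $P(\lambda)$ is a minimum-cost flow problem on those pairs, with one extra vertex joined to each $x$ at cost $p(x)$. We apply Theorem \ref{thm:MCF}.\footnote{The costs are first rounded to $O(\log(n\Delta))$ bits, with relative error at most $1/n$. This changes the cost bounds in this section by $O(T/n)$, which we absorb into $\eps T$.}

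A full plan is feasible, so $C+Q\le T$. Since $\|b-b'\|_\sfD\le C$, the triangle inequality gives $T\le C+T'$ and $T'\le T+C\le2T$. The last sum equals $\lambda^{-q}Q$.
\end{proof}

In particular $T\le C+T'\le3T$. For $q<1$, a suitable choice of $\lambda$ gives a much better bound.

\begin{lemma}\label{lem:concave}
Let $q<1$ and $\eps\in(0,1)$. Choose $\kappa\ge2$ with $(2/\kappa)^{1-q}\le\eps$ and $2\kappa^{-q}\le\eps$. If also $\lambda\le\kappa^{-2}$, then
\[
C+T'\le(1+2\eps)T+\kappa^{2q}Q.
\]
\end{lemma}

\begin{proof}
We add a dual solution for $P(\lambda)$ to a smoothed dual solution for $b'$.

The penalty $p$ is $1$-Lipschitz for $\sfD$. Hence $\sfD'(x,y)=\min\{\sfD(x,y),p(x)+p(y)\}$, with an extra point $*$ at distance $p(x)$ from each $x$, is a pseudometric. We have $P(\lambda)=\|b\|_{\sfD'}$. Take an optimal potential $\varphi_0$ in \eqref{eq:KR} that vanishes at $*$. Then $\varphi_0$ is $1$-Lipschitz for $\sfD$, $|\varphi_0|\le p$, and $\ip{\varphi_0}{b}=P(\lambda)\ge C$.

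Next let $\varphi$ be $1$-Lipschitz for $\sfD$ with $\ip{\varphi}{b'}=T'$. Put $\lambda'=\kappa^2\lambda\le1$, and define
\[
\varphi_1(x)=\min_z\Big(\varphi(z)+\big(\sfd(x,z)+\lambda'r(z)\big)^q\Big).
\]
Then $\varphi\le\varphi_1\le\varphi+\kappa^{2q}p$, where the upper bound comes from $z=x$. Each function under the minimum is $1$-Lipschitz for $\sfD$, so $\varphi_1$ is too. Moreover $\sfd(x,z)+\lambda'r(z)\ge\lambda'r(x)$ for every $z$. Bounding the derivative of $t\mapsto t^q$ therefore gives
\begin{equation}\label{eq:smooth}
|\varphi_1(x)-\varphi_1(y)|\le\sfd(x,y)\,\big(\lambda'\min\{r(x),r(y)\}\big)^{q-1}.
\end{equation}

Call two distinct points \emph{close} if $\sfd(x,y)\le\kappa\lambda\max\{r(x),r(y)\}$. Since $\kappa\lambda\le1/2$, close points have values of $r$ within a factor $2$ of each other. For a close pair, \eqref{eq:smooth} is thus at most $(2/\kappa)^{1-q}\sfD(x,y)\le\eps\sfD(x,y)$. For any other pair,
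\[
|\varphi_0(x)-\varphi_0(y)|\le p(x)+p(y)\le2\kappa^{-q}\sfD(x,y)\le\eps\sfD(x,y).
\]
It follows that $\varphi_0+\varphi_1$ is $(1+\eps)$-Lipschitz for $\sfD$.

Because $\kappa\ge2^{1/q}$, every pair used by $\pi$ is close. Hence $\ip{\varphi_1}{b-b'}\ge-\eps C\ge-\eps T$. Also $\ip{\varphi_1}{b'}\ge T'-\kappa^{2q}Q$. By \eqref{eq:KR},
\[
(1+\eps)T\ \ge\ \ip{\varphi_0+\varphi_1}{b}\ \ge\ C+T'-\kappa^{2q}Q-\eps T.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transport}]
We may assume $\eps\le1/2$. If $q=1$, take $\lambda=\lambda_{\min}=1/(2c)$, so that $T\le C+T'\le3T$.

If $q<1$, take $\kappa$ as in Lemma \ref{lem:concave} and let $K=\lceil2\kappa^{2q}/\eps\rceil$. Set
\[
\lambda_i=2^{-i/q}\min\{\kappa^{-2},2^{-1/q}/c\}\quad(0\le i\le K),\qquad\lambda_{\min}=\lambda_K.
\]
Solve each problem $P(\lambda_i)$, and let $Q_i$ be the penalty part of the solution. Passing from $\lambda_i$ to $\lambda_{i+1}$ halves the penalties, so $P(\lambda_{i+1})\le P(\lambda_i)-Q_i/2$. Hence $\sum_{i<K}Q_i\le2T$. We use the solution with the least $Q_i$, which has $\kappa^{2q}Q_i\le\eps T$. Lemma \ref{lem:concave} gives $T\le C+T'\le(1+3\eps)T$.

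In either case, apply Theorem \ref{thm:hubs} to the metric $\sfD$, the vector $b'$ and the set $S$, with accuracy $\eps'=\eps\lambda_{\min}^q/3$. This accuracy depends only on $c$, $q$ and $\eps$. We may therefore fix $m=\lfloor n^{\gamma'}\rfloor$ in advance, where $\gamma'$ is the exponent of Theorem \ref{thm:hubs} for $\eps'$. By Lemma \ref{lem:cancel}, the output $Z'$ satisfies
\[
|Z'-T'|\le\eps'(2+\lambda_{\min}^{-q})T\le\eps T.
\]
We return $((C+Z')/(1-\eps))^{1/q}$, which has the required accuracy after rescaling $\eps$. The runtime is $\tO(nm+n^2/m^\delta+(n^2/m)^{1+o(1)}+n^{2-\gamma'})=\tO(n^{2-\Omega(1)})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hubs}}\label{sec:hubs}

Let $b$ be a zero-sum vector, and let $\sfd$ be an arbitrary metric. We call the points of $S$ hubs. Let $s(x)$ be a hub nearest to $x$, and put
\[
r(x)=\sfd(x,s(x)),\qquad\sigma_x=\operatorname{sign}(b_x),\qquad T=\|b\|_\sfd,\qquad R=\sum_x|b_x|\,r(x).
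\]
Fix a constant $\eta\le\min\{\eps/8,1/2\}$ such that $1/\eta$ is an integer. A pair is \emph{short} if $\sfd(x,y)\le(r(x)+r(y))/\eta$. A hub $h$ is \emph{available} to $x$ if $\sfd(x,h)\le3r(x)/\eta$. In particular, $s(x)$ is available to $x$.

Let $\Psi$ be the set of $1$-Lipschitz functions on $S$ that vanish at one fixed hub. These are the prices. For $\psi\in\Psi$, define
\begin{align*}
u_\psi(x)&=\min_{h\text{ available to }x}\big(\sigma_x\psi(h)+\sfd(x,h)\big),\\
F_\pi(\psi)&=\sum_{x,y}\pi(x,y)\sfd(x,y)+\sum_x\ell_\pi(x)u_\psi(x).
\end{align*}
Let $F(\psi)$ be the minimum of $F_\pi(\psi)$ over partial plans $\pi$ supported on short pairs. Fix a maximizer $\psi^*$ of $F$ on $\Psi$, and write $F^*=F(\psi^*)$.

\begin{lemma}\label{lem:prices}
$T\le F^*\le(1+2\eta)T$.
\end{lemma}

\begin{proof}
Let $\varphi$ be optimal in \eqref{eq:KR}, shifted so that $\psi=\varphi|_S$ lies in $\Psi$. Then $u_\psi(x)\ge\sigma_x\varphi(x)$ and $\sfd(x,y)\ge\varphi(x)-\varphi(y)$. So $F_\pi(\psi)\ge\ip{\varphi}{b}=T$ for every $\pi$.

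For the upper bound, fix any $\psi\in\Psi$, and restrict an optimal full plan to its short pairs. A unit of mass on a discarded pair $(x,y)$ now costs
\begin{align*}
u_\psi(x)+u_\psi(y)&\le\psi(s(x))-\psi(s(y))+r(x)+r(y)\\
&\le\sfd(x,y)+2r(x)+2r(y)\le(1+2\eta)\,\sfd(x,y).\qedhere
\end{align*}
\end{proof}

For fixed prices, we can find a nearly optimal plan in implicit form. An \emph{implicit plan} divides the mass at each point explicitly into pieces, with $\tO(n)$ pieces in total. Each piece is either unused or matched to a piece of the same mass. A query reveals the partner of a given piece.

\begin{lemma}\label{lem:implicit}
There is $\gamma_0>0$, depending only on $\eta$, with the following property. Given $\psi\in\Psi$, in time $\tO(n|S|+n^{2-\gamma_0})$ one can build an implicit plan $\pi$ on short pairs, with query time $O(n^{2-\gamma_0})$, such that $F_\pi(\psi)\le F(\psi)+7\eta R$ with high probability.
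\end{lemma}

\begin{proof}
Compute $u_\psi$ in time $O(n|S|)$. For a short pair with $b_x>0>b_y$, define the \emph{gain} $g(x,y)=u_\psi(x)+u_\psi(y)-\sfd(x,y)$. Then
\[
F_\pi(\psi)=\sum_x|b_x|u_\psi(x)-\sum_{x,y}\pi(x,y)g(x,y),
\]
so the task is to maximize the total gain up to an additive $7\eta R$. We claim that
\begin{equation}\label{eq:gain}
g(x,y)\le2\min\{r(x),r(y)\}.
\end{equation}
Suppose $r(y)\le r(x)$; the other case is symmetric. The hub $h=s(y)$ has $\sfd(x,h)\le\sfd(x,y)+r(y)\le3r(x)/\eta$, so it is available to both points. When both use it, its price cancels, and $g(x,y)\le\sfd(x,h)+r(y)-\sfd(x,y)\le2r(y)$.

\emph{Bands.} By \eqref{eq:gain}, points with $r(x)=0$ can be left unused. Put every other point in the class $i\ge0$ for which $\eta^{-i}\le r(x)<\eta^{-i-1}$. Among the residues of $i$ modulo $1/\eta$, choose one whose classes contribute at most $\eta R$ to $R$, and leave their points unused. By \eqref{eq:gain}, this loses at most $2\eta R$.

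The other classes form $O(1+\log\Delta)$ \emph{bands} of consecutive classes. A pair in two different bands has $\min\{r(x),r(y)\}\le\eta\max\{r(x),r(y)\}$. Forbidding all such pairs loses at most another $2\eta R$. Within one band, the values of $r$ differ by a factor of at most $L=\eta^{-1/\eta}$.

\emph{Pieces.} For a band $\beta$, let $R_\beta$ be its contribution to $R$, and let $r_\beta$ be its largest value of $r$. Cut the mass at each of its points into pieces of mass $w=\eta R_\beta/(nr_\beta)$ and one smaller piece, which is left unused. This loses at most $nw\cdot2r_\beta=2\eta R_\beta$. The band has total mass at most $LR_\beta/r_\beta$, so it has at most $N=Ln/\eta$ pieces of mass $w$. By the integrality of the bipartite matching polytope, the best plan on these pieces is a matching.

\emph{Matching.} Pad both sides to $N$ vertices with dummies. Let $g_+=\max\{g,0\}$ on short pairs, and $g_+=0$ on all other pairs, including those with a dummy. Assign each pair the cost $2-g_+/(2r_\beta)\in[1,2]$. If $\Gamma$ is the largest total of $g_+$ over a matching, the cheapest perfect matching costs $2N-\Gamma/(2r_\beta)$. Theorem \ref{thm:BR} with $\xi=\eta/(4L)$ gives a matching $M$ with
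\[
2(1-\xi)N-\frac{g_+(M)}{2r_\beta}\ \le\ 2N-\frac{\Gamma}{2r_\beta}.
\]
Thus $g_+(M)\ge\Gamma-4\xi Nr_\beta$. We keep the pairs of $M$ with $g_+>0$. Since each has mass $w$, the loss is at most $4\xi Nr_\beta w=\eta R_\beta$.

The four losses add up to at most $(2+2+2+1)\eta R$. As $N=O(n)$, the time bounds follow from Theorem \ref{thm:BR}.
\end{proof}

Sampling from the implicit plan gives an approximate supporting hyperplane for $F$.

\begin{lemma}\label{lem:affine}
Given $\psi\in\Psi$, in time $\tO(n|S|+n^{2-\gamma_0})$ one can compute an affine function $\hat A$ on $\mathbb R^S$ such that, with high probability,
\[
\hat A(\psi)\le F^*+8\eta R,\qquad\hat A(\psi^*)\ge F^*-\eta R,\qquad|\hat A(\chi)|\le8(T+R)/\eta\quad\text{for all }\chi\in\Psi.
\]
\end{lemma}

\begin{proof}
Take $\pi$ from Lemma \ref{lem:implicit}. Let $h(x)$ be a hub attaining $u_\psi(x)$, and define the affine function
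\[
A(\chi)=\sum_{x,y}\pi(x,y)\sfd(x,y)+\sum_x\ell_\pi(x)\big(\sigma_x\chi(h(x))+\sfd(x,h(x))\big).
\]
Then $A(\psi)=F_\pi(\psi)\le F^*+7\eta R$ and $A(\psi^*)\ge F_\pi(\psi^*)\ge F^*$.

The prices may be huge, so we separate out a part of $A$ that can be computed exactly:
\begin{equation}\label{eq:split}
A(\chi)=\sum_xb_x\chi(s(x))+\sum_{x,y}\pi(x,y)\,a_{xy}(\chi)+\sum_x\ell_\pi(x)\,a_x(\chi),
\end{equation}
where
\begin{align*}
a_{xy}(\chi)&=\sfd(x,y)-\chi(s(x))+\chi(s(y)),\\
a_x(\chi)&=\sfd(x,h(x))+\sigma_x\big(\chi(h(x))-\chi(s(x))\big).
\end{align*}
For $\chi\in\Psi$, a short pair has $|a_{xy}(\chi)|\le3(r(x)+r(y))/\eta$. Availability of $h(x)$ gives $|a_x(\chi)|\le7r(x)/\eta$. If $R=0$, the last two sums in \eqref{eq:split} vanish and we return $A$.

Otherwise, sample a piece with probability equal to its mass times $r(x)/R$, where $x$ is its location, and query its partner. If the piece is unused, take the function $Ra_x/r(x)$. If it belongs to a matched pair $(x,y)$, on either side, take $Ra_{xy}/(r(x)+r(y))$. This random affine function is bounded by $7R/\eta$ on $\Psi$, and its expectation is the total of the last two sums in \eqref{eq:split}.

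Let $\hat A$ be the first sum in \eqref{eq:split} plus the average of $O(\eta^{-4}\log n)$ independent samples. By Hoeffding's inequality, with high probability $|\hat A-A|\le\eta R$ at the two points $\psi$ and $\psi^*$. This proves the first two claims.

For the third, extend $\chi$ to a $1$-Lipschitz function on $[n]$. By \eqref{eq:KR}, the first sum in \eqref{eq:split} is at most $T+R$ in absolute value. Hence $|\hat A(\chi)|\le T+R+7R/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hubs}]
Let $m=|S|$. If $m=1$, then $\Psi=\{\psi^*\}$ and we output $\hat A(\psi^*)$. Otherwise, $\Psi$ is a polytope in $\mathbb R^{m-1}$ that contains $[-\frac12,\frac12]^{m-1}$ and lies in $[-\Delta,\Delta]^{m-1}$.

Run the ellipsoid method for $O(m^2\log(m\Delta/\eta))$ steps, starting from a ball of radius $m\Delta$. If the current center $\psi_t$ is outside $\Psi$, cut along a violated constraint. If it is inside, compute $\hat A_t$ by Lemma \ref{lem:affine}, record $Z_t=\hat A_t(\psi_t)$, and keep the halfspace $\{\chi:\hat A_t(\chi)\ge Z_t\}$. Stop early if $\hat A_t$ is constant on $\Psi$. Output the largest recorded value $Z$.

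\textbf{Accuracy.} Lemma \ref{lem:affine} gives $Z\le F^*+8\eta R$. We claim that some recorded value is at least $F^*-2\eta(T+R)$. Suppose not, and consider
\[
\Psi'=\psi^*+\theta(\Psi-\psi^*)\subseteq\Psi,\qquad\theta=\eta^2/16.
\]
For every $\chi\in\Psi'$ and every recorded step, Lemma \ref{lem:affine} gives
\[
\hat A_t(\chi)\ \ge\ \hat A_t(\psi^*)-\theta\cdot16(T+R)/\eta\ \ge\ F^*-2\eta(T+R)\ >\ Z_t.
\]
So the method never stops early, and never cuts off any part of $\Psi'$. This body has volume at least $\theta^{m-1}$. Each step shrinks the volume of the ellipsoid by a factor $e^{-\Omega(1/m)}$, so the final ellipsoid has smaller volume than $\Psi'$. This contradiction proves the claim.

Together with Lemma \ref{lem:prices}, we obtain $|Z-T|\le8\eta(T+R)\le\eps(T+R)$.

\textbf{Runtime.} There are $\tO(m^2)$ steps, each taking time $\tO(nm+n^{2-\gamma_0})$. We may assume $\gamma_0\le1/2$. With $\gamma=\gamma_0/3$ and $m\le n^\gamma$, the total is $\tO(n^{2-\gamma})$.
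\end{proof}

\paragraph{AI Disclosure.} The results and text of this paper were produced by an AI system, Claude.

\end{document}
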